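\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\calA{\mathcal{A}}
\newcommand\calC{\mathcal{C}}
\newcommand\calG{\mathcal{G}}
\newcommand\calK{\mathcal{K}}
\newcommand\calM{\mathcal{M}}
\newcommand\calR{\mathcal{R}}
\newcommand\calS{\mathcal{S}}
\newcommand\calV{\mathcal{V}}
\newcommand\mm{\mathfrak{m}}
\newcommand\an{\mathsf{a}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title[Two intervals at an arbitrary radius]{Von Neumann entropy of two disjoint intervals for the compact boson at an arbitrary radius}
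\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We calculate the vacuum mutual information of two disjoint intervals for the compact free boson, at every compactification radius and every cross ratio. Calabrese, Cardy and Tonni, \texttt{arXiv:0905.2069}, expressed the $n$th moment of the reduced density matrix through theta functions of genus $n-1$, and left the continuation in $n$ open. We prove that these theta functions have a unique continuation of Carlson type to $\Re n>1/2$, and that its derivative at $n=1$ yields the mutual information in the sense of Araki. The result is an explicit convergent integral. We also justify the replica method for two intervals in all lattice theories of free bosons. The proof combines a Ward inequality for finitely many oscillators with rational interpolation of a Stieltjes function.
\end{abstract}

\maketitle
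\tableofcontents

\section{Introduction}

In a pure state, the entanglement between a region $P$ and its complement is measured by the von Neumann entropy $S(\rho_P)=-\Tr\rho_P\ln\rho_P$ of the reduced density matrix. If $P$ is one interval in a critical one-dimensional system, the universal part of this entropy sees only the central charge \cite{CC04,JK04}. If $P=P_1\cup P_2$ consists of two intervals, the mutual information
\[
I=S(\rho_{P_1})+S(\rho_{P_2})-S(\rho_P)
\]
is expected to depend on the whole operator content of the conformal field theory. The basic example is the compact free boson, which describes Luttinger liquids such as the critical XXZ chain. It has central charge $1$ and a parameter $\eta>0$, proportional to the square of the compactification radius. Furukawa, Pasquier and Shiraishi \cite{FPS} observed numerically that $I$ depends on $\eta$.

Calabrese, Cardy and Tonni \cite{CCT09} computed the integer moments in this theory. Up to elementary factors and a normalisation, $\Tr\rho_P^n$ equals
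\begin{equation}\label{eq:CCT}
\mathcal F_n=\frac{\Theta(0|\eta\Gamma)\,\Theta(0|\Gamma/\eta)}{\Theta(0|\Gamma)^2},
\end{equation}
where $\Theta$ is the Riemann theta function and $\Gamma$ is the $(n-1)\times(n-1)$ matrix \eqref{eq:Gamma} below. The replica method asks for the derivative of \eqref{eq:CCT} at $n=1$. But $n-1$ is the number of summation variables in $\Theta$, and apart from the case $\eta=1$, where $\mathcal F_n=1$, they obtained the continuation only in limiting regimes \cite{CCT09,CCT11}. Brightmore \emph{et al.}\ \cite{BGIKMMV} point to this gap in their study of two blocks of free fermions, which was our starting point.

The problem has since been approached by numerical extrapolation \cite{DCT,RVJN}, and by a generating function of the moments that D'Hoker, Dong and Wu \cite{DDW} tested numerically in the limiting regimes. Jia \cite{Jia} avoids replicas and derives a formal long-distance expansion to all orders. Gaussian theories are better understood: the mutual information is known for free fermions \cite{CFH}, with a proof by Longo and Xu \cite{LX}, and for the current without its charged fields \cite{ACHP}. Xu \cite{Xu} has recently proved finiteness for all conformal nets, and an identity relating complementary pairs of intervals. These general results do not determine the function $I$.

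There are really two questions: whether a continuation of moderate growth exists, and whether it gives the entropy. In a system with a cut-off both answers follow from Carlson's theorem, because $|\Tr\rho^n|\le1$ for $\Re n\ge1$. The theta function, however, is a \emph{quotient} of two such traces, and at non-real $n$ the resulting bound on the quotient diverges as the cut-off is removed.

We overcome this by letting the cut-off depend on $n$. The theta function is a functional of a single Stieltjes function. If that function is replaced by a rational one, the functional becomes the partition function of finitely many oscillators, in the spirit of Caldeira and Leggett \cite{CL}. (The discretisation of such oscillator baths by Gauss quadrature is a known device, see \cite{WP}.) We show that this partition function is sensitive essentially only to the values of the rational function at the points $\sin^2(\pi k/n)$ and near the half-line $[1,\infty)$. Interpolating there, we gain accuracy faster than the bound on the quotient deteriorates.

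In summary, we answer both questions affirmatively, for every radius and more generally for every charge lattice, and we obtain a convergent formula for the mutual information of the compact boson.

\section{The main result}

Let $t_1<t_2<t_3<t_4$, $P_1=(t_1,t_2)$, $P_2=(t_3,t_4)$, $P=P_1\cup P_2$ and
\[
x=\frac{(t_2-t_1)(t_4-t_3)}{(t_3-t_1)(t_4-t_2)}\in(0,1).
\]
Following \cite{CCT09}, put $F_y(x)={}_2F_1(y,1-y;1;x)$, $\beta_y=F_y(1-x)/F_y(x)$ and
\begin{equation}\label{eq:Gamma}
\Gamma_{rs}=\frac{2i}{n}\sum_{k=1}^{n-1}\sin\Big(\frac{\pi k}{n}\Big)\,\beta_{k/n}\cos\frac{2\pi k(r-s)}{n}\qquad(1\le r,s\le n-1).
\end{equation}
For a lattice $L\subset\R^d$ of rank $d$ define
\begin{equation}\label{eq:Theta}
\Theta_n(L)=\sum_{m_1,\dots,m_{n-1}\in L}\exp\Big(i\pi\sum_{r,s}\Gamma_{rs}\,m_r\cdot m_s\Big),\qquad \Theta_1(L)=1.
\end{equation}
The dot is the Euclidean product. Thus $\Theta_n(\sqrt\eta\,\Z)=\Theta(0|\eta\Gamma)$. Throughout the paper we write
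\[
n=a+ib,
\]
and $C$ denotes constants that may depend on $x$ and $L$ and may change from line to line.

\begin{theorem}\label{thm:cont}
There is a connected open set $\Omega_d\subset\C$, containing the half-line $(\frac12,\infty)$ and the half-plane $a>d$, and a unique holomorphic function $\Theta(\,\cdot\,;L)$ on $\Omega_d$ such that $\Theta(n;L)=\Theta_n(L)$ for $n=1,2,\dots$ and
\begin{equation}\label{eq:growth}
|\Theta(n;L)|\le Ce^{Ca+\tau|b|}\qquad(a\ge a_0)
\end{equation}
for some $a_0$ and some $\tau<\pi$. If $d=1$, then $\Omega_1$ is the half-plane $a>\frac12$, and \eqref{eq:growth} holds with some $a_0<1$ and $\tau<\pi/2$.
\end{theorem}

Uniqueness is Carlson's theorem: a holomorphic function that satisfies \eqref{eq:growth} with $\tau<\pi$ and vanishes at the large integers is zero.

Next we recall the field theories, see \cite{PS,BMT,DX,AGT}. On real test functions put
\begin{equation}\label{eq:forms}
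g(\chi,f)=\frac1{4\pi}\int\chi\,|D|f\,dt,\qquad \sigma(\chi,f)=\frac1{2\pi}\int\chi f'\,dt,\qquad D=-i\frac{d}{dt}.
\end{equation}
A chiral current is generated by Weyl operators with $W(\chi)W(f)=e^{-i\sigma(\chi,f)/2}W(\chi+f)$, and its vacuum is $\omega(W(f))=e^{-g(f,f)/2}$. For $d$ currents $f$ takes values in $\R^d$, and both forms are summed over the components. In $\sigma$ the right-moving components enter with the sign $+$ and the left-moving ones with the sign $-$.

Suppose that $L$ is integral for the bilinear form with these signs. The von Neumann algebra $\calA(P_j)$ of the lattice theory is generated by unitaries $W(f)$, where $f'\in C_c^\infty(P_j;\R^d)$, $f=0$ to the left of $P_j$, and $f=2\pi q$ with $q\in L$ to the right. The product $W(\chi)W(f)$ is $W(\chi+f)$ up to a phase. The gauge torus $\T=\R^d/2\pi L^*$ acts by $W(f)\mapsto e^{iq\cdot\phi}W(f)$ and preserves the vacuum. The case $L=\Z$ is the chiral free fermion. The compact boson has one current of each chirality and
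\[
L=\Big\{\tfrac1{\sqrt2}\big(j\sqrt\eta+k/\sqrt\eta,\ j\sqrt\eta-k/\sqrt\eta\big):j,k\in\Z\Big\},
\]
which is isometric to $\eta^{1/2}\Z\oplus\eta^{-1/2}\Z$.

These theories have the split property, cf.\ \cite{BDL,LX}: $\calM=\calA(P_1)\vee\calA(P_2)$ is the tensor product of the two algebras, graded if $L$ is odd. The \emph{mutual information} is Araki's relative entropy $I_L=S(\omega\,\|\,\omega\otimes\omega)$ on $\calM$. This definition involves neither replicas nor a cut-off.

\begin{theorem}\label{thm:main}
For every lattice theory,
\begin{equation}\label{eq:IL}
I_L=-\frac d6\ln(1-x)+\Theta'(1;L)-d\,\Theta'(1;\Z).
\end{equation}
For all $\eta>0$ and $0<x<1$, the mutual information of the compact boson is
\begin{equation}\label{eq:Ieta}
I=-\frac13\ln(1-x)+D_\eta+D_{1/\eta}-2D_1,
\end{equation}
where $D_\eta=\Theta'(1;\sqrt\eta\,\Z)$ is given by the absolutely convergent integral
\begin{equation}\label{eq:D}
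D_\eta=\int_0^\infty\bigg(\sum_{n=2}^\infty\frac{(-t)^{n-2}}{(n-1)!}\big(\Theta_n(\sqrt\eta\,\Z)-1\big)\bigg)dt .
\end{equation}
Moreover, let $R$ be sufficiently large and put $b_k=\sum_{j=0}^k(-1)^j\binom kjR^{-j}\Theta_{j+1}(\sqrt\eta\,\Z)$. Then
\begin{equation}\label{eq:Newton}
\Theta(n;\sqrt\eta\,\Z)=R^{n-1}\sum_{k=0}^\infty(-1)^k\binom{n-1}{k}b_k\quad(a\ge1),\qquad D_\eta=\ln R-\sum_{k=1}^\infty\frac{b_k}{k},
\end{equation}
and both series converge absolutely.
\end{theorem}

The last series has the form proposed in \cite{DDW}. Both theorems will follow from Lemma \ref{lem:main}, stated at the end of the next section.

\section{Some preliminary calculations}\label{sec:prelim}

A \emph{Stieltjes function} is a non-zero function of the form
\[
G(u)=c+\int_{[0,\infty)}\frac{d\mu(z)}{u+z},\qquad c\ge0,\quad\mu\ge0.
\]
Equivalently, $G$ is holomorphic off $(-\infty,0]$, positive on $(0,\infty)$, and $\Im G\le0$ in the upper half-plane. We denote by $\calR$ the class of finite sums
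\begin{equation}\label{eq:R}
G(u)=c+\sum_j\frac{c_j}{u+z_j},\qquad c,\,c_j,\,z_j>0 .
\end{equation}
We shall use the variables
\[
y=\xi+is\quad(0<\xi<1),\qquad v=\sin\pi y,\qquad u=v^2 .
\]
We have $\Re v\ge|v|\sin\pi\xi$, $|u+z|\ge|v|\,\Re(v+z/v)$ and $\Re\frac{v}{u+z}\ge\frac{\Re v}{|u|+z}$. Hence $vG(v^2)$ has positive real part, and
\begin{equation}\label{eq:St}
|u+z|\ge(|u|+z)\sin\pi\xi,\qquad \sin\pi\xi\le\frac{|G(u)|}{G(|u|)}\le\frac1{\sin\pi\xi},\qquad
\Big|\ln\frac{G(|u|)}{G(1)}\Big|\le\big|\ln|u|\big| .
\end{equation}

For a positive integer $n$ put $u_k=\sin^2(\pi k/n)$, $\hat q_k=\sum_{r=1}^nq_re^{2\pi ikr/n}$ and
\begin{equation}\label{eq:Zn}
Z_n(G)=\sum_{\substack{q_1,\dots,q_n\in L\\ q_1+\dots+q_n=0}}\exp\Big(-\frac1{2n}\sum_{k=1}^{n-1}G(u_k)\,|\hat q_k|^2\Big).
\end{equation}
In \eqref{eq:Theta} substitute $q_r=m_r-m_{r-1}$, where $m_0=m_n=0$. Since $|\hat q_k|^2=4u_k|\hat m_k|^2$, we obtain
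\begin{equation}\label{eq:calG}
\Theta_n(L)=Z_n(\calG),\qquad \calG(\sin^2\pi y)=\frac{\pi\beta_y}{\sin\pi y}.
\end{equation}

We now recover $\calG$ from the forms \eqref{eq:forms}. Let $\calK$ be the space of real $f\in C_c^\infty(\R)$ with $f'\in C_c^\infty(P)$, and let $2\pi\ell(f)$ be the value of $f$ on the gap $[t_2,t_3]$. Let $\overline\calK$ be the completion with respect to $g$. The functional $\ell$ is continuous, because $g(f,f)$ is a multiple of $\iint|f(s)-f(t)|^2(s-t)^{-2}ds\,dt$. Also $\sigma(\chi,f)=2g(\chi,\mathsf Hf)$, where the Hilbert transform $\mathsf H$ is an isometry for $g$.

Let $\calV\subset\overline\calK$ be a closed subspace on which $\ell\neq0$. Let $\ell_\calV\in\calV$ represent $\ell$, and let $J$ be the compression of $\mathsf H$ to $\calV$. It is an antisymmetric contraction, so $\Delta=-J^2$ satisfies $0\le\Delta\le1$. For $0<y<1$ define $G_\calV$ by
\begin{equation}\label{eq:GV}
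\frac1{G_\calV(u)}=g\big(\ell_\calV,(1+J\cot\pi y)^{-1}\ell_\calV\big)=g\Big(\ell_\calV,\frac{u}{\Delta+u(1-\Delta)}\,\ell_\calV\Big).
\end{equation}
The last expression shows that $G_\calV$ extends to a Stieltjes function, which is unchanged if $\sigma$ is replaced by $-\sigma$. Consider the complex bilinear form $Q_y=g+\frac12\cot(\pi y)\,\sigma$. The vectors $f$ with $Q_y(\chi,f)=0$ for all $\chi\in\calV\cap\ker\ell$ are the multiples of $(1+J\cot\pi y)^{-1}\ell_\calV$. The multiple $f_y$ with $\ell(f_y)=1$ satisfies
\begin{equation}\label{eq:crit}
Q_y(\chi,f_y)=G_\calV(u)\,\ell(\chi)\qquad(\chi\in\calV).
\end{equation}

The form $\sigma$ is non-degenerate on $\calK^0=\calK\cap\ker\ell=C_c^\infty(P)$. Choose increasing finite-dimensional subspaces $\calK^0_N\subset\calK^0$ with dense union, on each of which $\sigma$ is non-degenerate. Fix $f_*\in\calK$ with $\ell(f_*)=1$ and put $\calK_N=\calK_N^0+\R f_*$. There is a unique $e_N\in\calK_N$ with $\ell(e_N)=1$ and $\sigma(e_N,\calK_N)=0$.

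\begin{proposition}\label{prop:G}
We have $G_{\overline\calK}=\calG$, so $\calG$ is a Stieltjes function. Moreover $G_{\calK_N}\in\calR$, and $G_{\calK_N}\to\calG$ on $(0,\infty)$.
\end{proposition}

\begin{proof}
For $0<y<1$ we use the twisted differential of \cite{DFMS},
\[
\psi(t)=(t-t_1)^{-y}(t-t_2)^{y-1}(t-t_3)^{-y}(t-t_4)^{y-1}.
\]
It is holomorphic off $\overline P$ and $O(t^{-2})$ at infinity. Its boundary values $\psi_\pm$ equal $e^{\pm i\pi y}|\psi|$ on $P_1$, $-|\psi|$ on the gap, and $-e^{\pm i\pi y}|\psi|$ on $P_2$. Define $f$ by $f'=\psi_+-\psi_-$ and $f(t_1)=0$. Then $f'$ lives on $P$, has integral zero, and belongs to $L^p$ for some $p>1$. Approximating $f'$ in $L^p$ and using the Sobolev embedding, we see that $f$ lies in the complexification of $\overline\calK$. Since $|D|f=-i(\psi_++\psi_-)$,
\[
|D|f+f'\cot\pi y=\frac{e^{-i\pi y}\psi_+-e^{i\pi y}\psi_-}{\sin\pi y}.
\]
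This vanishes on $P$ and equals $2i|\psi|$ on the gap. Therefore
\[
Q_y(\chi,f)=i\ell(\chi)\int_{t_2}^{t_3}|\psi|\,dt,\qquad \ell(f)=\frac{i\sin\pi y}{\pi}\int_{t_1}^{t_2}|\psi|\,dt .
\]
Send $t_1,\dots,t_4$ to $0,x,1,\infty$ by a M\"obius map. Euler's integral for ${}_2F_1$ shows that the quotient of the two integrals is $\beta_y$. Now \eqref{eq:crit} gives $G_{\overline\calK}=\calG$.

The function $G_{\calK_N}$ is rational. It is finite at $0$, since $\Delta e_N=0$ and $\ell(e_N)\ne0$. It is positive at $\infty$, since $1$ is not an eigenvalue of $\Delta$. Indeed, for an eigenvector $f$ both $f$ and $\mathsf Hf$ would have compact support, which forces $f=0$. Thus $G_{\calK_N}\in\calR$. The compressions $J$ converge strongly, so the first expression in \eqref{eq:GV} gives convergence for $0<u\le1$. Vitali's theorem and \eqref{eq:St} give the rest.
\end{proof}

\begin{proposition}\label{prop:density}
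In the variable $\nu=\sqrt z$, the measure of $\calG$ satisfies, for some $c_*>0$,
\begin{equation}\label{eq:lower}
d\mu\ge\frac{c_*\,d\nu}{1+\nu^2}\qquad(\nu>0).
\end{equation}
\end{proposition}

\begin{proof}
The function $F_y(x)$ is the Legendre function $\mathsf P_{-y}(1-2x)$. The cross-product and connection formulae \cite[\S14.2, \S14.9]{DLMF} give
\[
F_y(x)F_{-y}(1-x)+F_{-y}(x)F_y(1-x)=\frac{2\sin\pi y}{\pi y}.
\]
Hence $F_{is}(x)\neq0$ and $\Re\beta_{is}=\sinh(\pi s)/(\pi s|F_{is}(x)|^2)$. By Stieltjes inversion, $d\mu=2\Re\beta_{is}\,d\nu$ with $\nu=\sinh\pi s$. For $x=\sin^2(\vartheta/2)$, Mehler's integral
\[
F_y(x)=\frac{\sqrt2}{\pi}\int_0^\vartheta\frac{\cos((y-\frac12)t)}{\sqrt{\cos t-\cos\vartheta}}\,dt
\]
gives $|F_{is}(x)|^2\le F_{1/2}(x)^2\cosh^2\pi s=F_{1/2}(x)^2(1+\nu^2)$.
\end{proof}

For $G\in\calR$, the sequence $Z_n(G)$ is continued by a quotient of traces $Z(n;G)$, see \eqref{eq:Z} below. Sections \ref{sec:transfer}--\ref{sec:complex} are devoted to the following lemma. Together with \eqref{eq:calG} and the two propositions, it proves Theorem \ref{thm:cont}.

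\begin{lemma}\label{lem:main}
Let $G$ be a Stieltjes function that satisfies \eqref{eq:lower}. Then $Z_n(G)$ has a continuation $Z(n;G)$ with all the properties listed in Theorem \ref{thm:cont}. If $G_N\in\calR$ and $G_N\to G$ on $(0,\infty)$, then $Z(a;G_N)\to Z(a;G)$ for all real $a>\frac12$, and $Z'(1;G_N)\to Z'(1;G)$.
\end{lemma}

\section{Expressing the theta series in terms of a transfer operator}\label{sec:transfer}

Let $G\in\calR$ be written as in \eqref{eq:R}, with repetitions among the $z_j$ allowed. Define $\epsilon_j,\gamma_j>0$ by
\[
z_j=\sinh^2(\epsilon_j/2),\qquad c_j=\tfrac12\gamma_j^2\sinh\epsilon_j .
\]
Take independent bosonic annihilation operators $\an_{j\alpha}$, $1\le\alpha\le d$, and put
\[
H=\sum_{j,\alpha}\epsilon_j\an_{j\alpha}^*\an_{j\alpha},\qquad X_\alpha=\sum_j\gamma_j(\an_{j\alpha}+\an_{j\alpha}^*),\qquad
h=\sum_{q\in L}e^{-c|q|^2/2}e^{iq\cdot(X+\phi)}\quad(\phi\in\T).
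\]
By Poisson summation, $h$ is a sum of Gaussians of variance $c$ in $X+\phi$. So it is smooth, periodic and positive, and $V_\alpha=\partial_\alpha\ln h$ satisfies $\partial_\alpha V_\alpha\ge-1/c$.

The transfer operator is $T=h^{1/2}e^{-H}h^{1/2}$. Its eigenvalues $\lambda_i$ are positive and at most $\|h\|$ times those of $e^{-H}$. Hence $\Tr T^a<\infty$ for all $a>0$, uniformly in $\phi$. With $d\phi$ the Haar probability measure, we define
\begin{equation}\label{eq:Z}
Z(n;G)=\frac1{\Tr e^{-nH}}\int_\T\Tr T^n\,d\phi\qquad(a>0).
\end{equation}
We write $A_{ik}$ for matrix elements in an eigenbasis of $T$, and put
\begin{gather}
w_{ik}(n)=\frac{\lambda_i+\lambda_k}2\cdot\frac{\lambda_i^n-\lambda_k^n}{\lambda_i-\lambda_k},\qquad z_{ik}=\frac{(\lambda_i-\lambda_k)^2}{4\lambda_i\lambda_k},\nonumber\\
\Pi_n(u;G)=\frac1{\Tr e^{-nH}}\int_\T\sum_{\alpha,i,k}|(V_\alpha)_{ik}|^2\,w_{ik}(n)\,\frac u{u+z_{ik}}\,d\phi .\label{eq:Pi}
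\end{gather}
Here $w_{ik}(n)=n\lambda_i^n$ if $\lambda_i=\lambda_k$. We have $|w_{ik}(n)|\le\frac{|n|}aw_{ik}(a)$ and $w_{ik}(a)\le\max(a,1)(\lambda_i^a+\lambda_k^a)$. So both functions are holomorphic for $a>0$, and by \eqref{eq:St}
\begin{equation}\label{eq:K}
|Z(n;G)|\le K_n(G)^dZ(a;G),\qquad |\Pi_n(u;G)|\le\frac{|n|K_n(G)^d}{a\sin\pi\xi}\,\Pi_a(|u|;G),
\end{equation}
where
\[
K_n(G)=\prod_j\frac{|1-e^{-n\epsilon_j}|}{1-e^{-a\epsilon_j}} .
\]
For fixed $G$ and $a\ge\frac12$ we get $Z=O(e^{Ca})$ and $\Pi_n=O(|n|e^{Ca}/\sin\pi\xi)$, with constants depending on $G$.

For a function $f$ of $u$ that is holomorphic and bounded on the closed substrips of $0<\Re y<1$, define
\begin{equation}\label{eq:Lambda}
\Lambda_nf=in\int_{\xi-i\infty}^{\xi+i\infty}(\cot\pi ny-\cot\pi y)\,f(\sin^2\pi y)\,dy,\qquad0<\xi<\min\big(1,\Re\tfrac1n\big).
\end{equation}
Since $\Im(ny)=as+b\xi$, we have
\begin{equation}\label{eq:kernel}
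|\cot\pi ny-\cot\pi y|\le Ce^{-\pi(|s|-|b|)}\qquad(a\ge\tfrac12,\ 0<\xi\le\tfrac12,\ |s|\ge|b|+1).
\end{equation}
When the line is moved to the right, each pole $y=k/n$ that it crosses contributes $2f(\sin^2(\pi k/n))$. For integer $n$, move it to $\Re y=1-\xi$ and substitute $y\mapsto1-y$. This gives $\Lambda_nf=\sum_{k=1}^{n-1}f(u_k)$.

\begin{proposition}\label{prop:var}
For $G\in\calR$ and positive integers $n$ we have $Z(n;G)=Z_n(G)$. If $G_0,G_1\in\calR$ and $G_t=(1-t)G_0+tG_1$, then for $a>\frac12$ and $0\le t\le1$
\begin{equation}\label{eq:var}
Z(n;G_t)-Z(n;G_0)=-\frac12\int_0^t\Lambda_n\big[(G_1-G_0)\,\Pi_n(\,\cdot\,;G_{t'})\big]\,dt' .
\end{equation}
Here $G_t$ is represented by the oscillators of $G_0$ and $G_1$ together.
\end{proposition}

\begin{proof}
Let $n$ be an integer, and expand each factor $h$ in $\Tr(he^{-H})^n$. The integral over $\phi$ imposes $\sum q_r=0$. In the Gibbs state of $nH$, the field $X_\alpha$ at integer imaginary times is Gaussian, with covariance $\sum_j\gamma_j^2\sum_{p\in\Z}e^{-\epsilon_j|r+pn|}$ at distance $r$. The discrete Fourier transform of this covariance is $\sum_jc_j/(u_k+z_j)$. This gives \eqref{eq:Zn}.

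Let $[\,\cdot\,]$ denote the sum \eqref{eq:Zn} with an extra factor inserted. Since $\sum q_r=0$,
\[
\tfrac1n\big[|\hat q_k|^2\big]=-\sum_{r=1}^{n-1}\Big(1-\cos\frac{2\pi kr}n\Big)[q_n\cdot q_r].
\]
Inserting a component of $q_r$ replaces one factor $h$ by $-iV_\alpha h$. Therefore
\[
-[q_n\cdot q_r]=\frac1{\Tr e^{-nH}}\int_\T\sum_\alpha\Tr(T^{n-r}V_\alpha T^rV_\alpha)\,d\phi .
\]
Summing geometric series, we find $\sum_r(1-\cos\frac{2\pi kr}n)\lambda_i^{n-r}\lambda_l^r=w_{il}(n)\,u_k/(u_k+z_{il})$. Thus $\frac1n[|\hat q_k|^2]=\Pi_n(u_k;G)$, and differentiating \eqref{eq:Zn} in $t$ gives \eqref{eq:var} for integer $n$.

Take $\xi=a/(4|n|^2)$ in \eqref{eq:Lambda}. By \eqref{eq:K} and \eqref{eq:kernel}, both sides of \eqref{eq:var} are holomorphic and $O((1+|n|)^Ce^{Ca})$ for $a>\frac12$. Carlson's theorem completes the proof.
\end{proof}

The next Ward inequality is an analogue of Gaussian domination. It is uniform in the number of oscillators and in $c$, and it holds for non-integer $a$.

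\begin{proposition}\label{prop:Ward}
For $G\in\calR$ and real $a,u>0$,
\[
0\le\Pi_a(u;G)\le\frac{d\,Z(a;G)}{G(u)} .
\]
\end{proposition}

\begin{proof}
Fix a component $\alpha$ and drop it from the notation. Put $w_{ik}=w_{ik}(a)$ and
\[
\langle A\rangle=\frac{\int\Tr(T^aA)\,d\phi}{\int\Tr T^a\,d\phi},\qquad
(A,A')=\frac{\int\sum_{i,k}\overline{A_{ik}}\,A'_{ik}\,w_{ik}\frac{z_{ik}}{u+z_{ik}}\,d\phi}{\int\Tr T^a\,d\phi}.
\]
The form $(\cdot,\cdot)$ is positive semidefinite. Let $\Pi$ be the contribution of our component to $\Pi_a(u;G)/Z(a;G)$. We must show that $\Pi\le1/G(u)$.

All sums below converge absolutely. Indeed, if $\mathcal N$ is the number operator, then $\mathcal N^pT$ is bounded for every $p$. So the eigenvectors of $T$ are Schwartz functions, $\mathcal N_{ii}\le(C_p/\lambda_i)^{1/p}$, and $\sum_i\lambda_i^a\mathcal N_{ii}<\infty$.

Since $\partial_\phi T=\frac12(VT+TV)$, for integer $n$ we have
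\[
0=\int\partial_\phi\Tr(T^nV)\,d\phi=\int\Big(\Tr(T^n\partial V)+\sum_{i,k}|V_{ik}|^2w_{ik}(n)\Big)d\phi .
\]
By Carlson's theorem the last integral also vanishes at $n=a$. With $\mathsf v=-\langle\partial V\rangle$ this says
\begin{equation}\label{eq:W1}
(V,V)=\mathsf v-\Pi,\qquad\text{and we know that}\quad\mathsf v\le1/c .
\end{equation}

From $\an_je^{-H}=e^{-\epsilon_j}e^{-H}\an_j$ and $[\an_j,h^{1/2}]=\frac12\gamma_jVh^{1/2}$ we get
\[
(\an_j-\tfrac12\gamma_jV)\,T=e^{-\epsilon_j}\,T\,(\an_j+\tfrac12\gamma_jV).
\]
Write $\lambda_i/\lambda_k=e^\theta$, so that $z_{ik}=\sinh^2(\theta/2)$. This relation and its adjoint become
\[
\sinh\tfrac{\epsilon_j-\theta}2\,(\an_j)_{ik}=\tfrac{\gamma_j}2\cosh\tfrac{\epsilon_j-\theta}2\,V_{ik},\qquad
\sinh\tfrac{\epsilon_j+\theta}2\,(\an_j^*)_{ik}=\tfrac{\gamma_j}2\cosh\tfrac{\epsilon_j+\theta}2\,V_{ik}.
\]
For $Y_j^\pm=\gamma_j(\an_j\pm\an_j^*)$ they imply
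\begin{equation}\label{eq:W2}
(z_j-z_{ik})(Y_j^+)_{ik}=c_jV_{ik},\qquad\sinh\epsilon_j\,(Y_j^-)_{ik}=\sinh\theta\,(Y_j^+)_{ik}.
\end{equation}
Let $A$ be $X$ or $V$. Then $[Y_j^-,A]=2\gamma_j^2\,\partial A$. Take the trace against $T^a$, and use the second equation in \eqref{eq:W2} together with $(\lambda_i^a-\lambda_k^a)\sinh\theta=4w_{ik}z_{ik}$. We obtain the sum rule
\[
\sum_{i,k}\overline{A_{ik}}\,(Y_j^+)_{ik}\,w_{ik}z_{ik}=c_j\Tr(T^a\partial A).
\]
The first equation in \eqref{eq:W2} now gives $(u+z_j)(A,Y_j^+)=c_j\langle\partial A\rangle+c_j(A,V)$. Divide by $u+z_j$ and sum over $j$. With $G^\circ=G(u)-c$ and \eqref{eq:W1} we find
\[
(V,X)=-G^\circ\Pi,\qquad(X,X)=G^\circ(1-G^\circ\Pi).
\]
If $G^\circ>0$, the inequality $|(V,X)|^2\le(V,V)(X,X)$ simplifies to $\Pi(1+\mathsf vG^\circ)\le\mathsf v$. If $G^\circ=0$, this holds by \eqref{eq:W1}. Since $0\le\mathsf v\le1/c$, we conclude that $\Pi\le1/(c+G^\circ)$.
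\end{proof}

\section{Estimation for real $n$}\label{sec:real}

\begin{proposition}\label{prop:real}
Let $a>\frac12$.
\begin{itemize}
\item[(i)] For $G\in\calR$ we have $Z(a;G)\le e^{Ca}$, where $C$ depends only on $L$ and on an upper bound for $|\ln G(1)|$.
\item[(ii)] Let $G_N\in\calR$ converge on $(0,\infty)$ to a Stieltjes function $G$. Then $Z(a;G_N)$ converges to a positive limit that does not depend on the choice of the sequence, and equals $Z_a(G)$ if $a$ is an integer. Moreover, $\ln Z(a;G_N)/(a-1)$ converges uniformly on $0<|a-1|<\frac12$.
\end{itemize}
\end{proposition}

\begin{proof}
For integer $a$, the convergence of $Z(a;G_N)$ to $Z_a(G)$ is clear from \eqref{eq:Zn}. Also, (i) extends by continuity in $a$. So assume that $a$ is not an integer. Move the line in \eqref{eq:Lambda} to $\xi=\frac12$ and discard the part that is odd in $s$:
\[
\Lambda_af=2\sum_{1\le k<a/2}f\Big(\sin^2\frac{\pi k}a\Big)+\int_\R f(\cosh^2\pi s)\,p_a(s)\,ds,\qquad p_a(s)=\frac{-a\sin\pi a}{\cosh2\pi as-\cos\pi a}.
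\]
Thus $\Lambda_a$ is a signed measure on $(0,\infty)$. Let $|\Lambda_a|$ be its variation. Propositions \ref{prop:var} and \ref{prop:Ward} give $|\partial_t\ln Z(a;G_t)|\le\frac d2|\Lambda_a|(|G_1-G_0|/G_t)$. Integrating in $t$, we get
\begin{equation}\label{eq:Lip}
\Big|\ln\frac{Z(a;G_1)}{Z(a;G_0)}\Big|\le\frac d2\,|\Lambda_a|\Big(\Big|\ln\frac{G_1}{G_0}\Big|\Big)\qquad(G_0,G_1\in\calR).
\end{equation}
The function $p_a$ has constant sign and integral $a-1-2\lfloor a/2\rfloor$, and
\[
|p_a(s)|\le\frac{a|\sin\pi a|}{\cosh2\pi as-1}.
\]
It follows that $|\Lambda_a|(1+|\ln u|)\le Ca$. Take $G_0=1$, for which $Z(a;G_0)=\int h^ad\phi$. Then \eqref{eq:Lip} and \eqref{eq:St} give (i).

By \eqref{eq:Lip}, \eqref{eq:St} and dominated convergence, $\ln Z(a;G_N)$ is a Cauchy sequence. Interlacing two sequences shows that the limit depends only on $G$. Finally, for $0<|a-1|<\frac12$ and $S\ge1$,
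\[
\frac1{|a-1|}\Big|\ln\frac{Z(a;G_N)}{Z(a;G_{N'})}\Big|\le\frac d2\sup_{1\le u\le\cosh^2\pi S}\Big|\ln\frac{G_N(u)}{G_{N'}(u)}\Big|+Ce^{-S}.
\]
This proves the last assertion, since $G_N\to G$ locally uniformly.
\end{proof}

\section{The rational approximations}\label{sec:rational}

In this section and the next, $G$ is the function of Lemma \ref{lem:main}, and constants may depend on it. We use multipoint Pad\'e approximants, cf.\ \cite{GL}. Besides their accuracy we need to control their poles, because the poles determine $K_n$.

\begin{proposition}\label{prop:Pade}
Let $v_0=1,v_1,\dots,v_{2m}$ be a list of points in $\Re v>0$ that is invariant under conjugation, counting repetitions. Put
\[
B(v)=\prod_i\frac{v_i-v}{v_i+v},\qquad\kappa=\sum_i\frac1{\Re v_i}.
\]
There is a function $\widehat G(u)=c+\sum_{j=0}^mc_j/(u+z_j)$, with $c\ge0$, $c_j>0$ and $0=z_0<z_1<\dots<z_m$, such that
\begin{gather}
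|\widehat G(v^2)-G(v^2)|\le8|B(v)|\,|G(v^2)|\qquad(\Re v>0,\ |B(v)|\le\tfrac14),\label{eq:acc}\\
\sum_{j=1}^m\ln\Big(1+\frac{r^2}{z_j}\Big)\le\sum_i\ln\Big(1+\frac r{|v_i|}\Big)+\frac12|\ln r|+\ln(C\kappa)\qquad(r>0).\label{eq:poles}
\end{gather}
\end{proposition}

\begin{proof}
The polynomial $p(z)=\prod_i(z+v_i^2)=\prod_i|i\sqrt z+v_i|^2$ is positive on $[0,\infty)$, and $d\mu/p$ has finite moments up to order $2m$. Let $z_j$ and $\varpi_j>0$ be the nodes and weights of its Gauss--Radau quadrature with fixed node $z_0=0$. This quadrature is exact up to degree $2m$. Put $c_j=\varpi_jp(z_j)$, and let $c$ be the constant term of $G$. Exactness for the polynomials $p(z)/(z+v_i^2)^l$, $l\ge1$, shows that $\widehat G-G$ vanishes at the points $v_i^2$, counting multiplicities.

The functions $\zeta(v)=vG(v^2)$ and $\hat\zeta(v)=v\widehat G(v^2)$ have positive real part. Fix $v_*$ and let $\Psi(w)=(w-\zeta(v_*))/(w+\overline{\zeta(v_*)})$. The function $\Psi\circ\hat\zeta-\Psi\circ\zeta$ is bounded by $2$ and divisible by the Blaschke product $B$, so it is bounded by $2|B|$. At $v_*$ this gives $|\widehat G-G|\le2|B|(|\widehat G|+|G|)$, and \eqref{eq:acc} follows.

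To a real polynomial $Q$ of degree at most $m$ associate $R_Q(v)=Q(-v^2)/\prod_i(v+v_i)$. Then
\[
\int|R_Q(i\sqrt z)|^2d\mu=\int Q^2\,\frac{d\mu}p=\sum_j\varpi_jQ(z_j)^2\ge\varpi_0Q(0)^2,
\]
with equality for $Q_*=\prod_{j\ge1}(z-z_j)$. Hence $Q_*$ minimises $\int|R_Q|^2d\mu/R_Q(0)^2$.

The function $(1-B(v))/v$ is of the form $R_Q$. Its value at $0$ is $2\sum1/v_i\ge2$. On the imaginary axis $|B|=1$ and $|B'|\le2\kappa$, so its squared modulus at $i\sqrt z$ is at most $8\kappa^2/(1+z)$. By minimality and \eqref{eq:lower},
\[
\int_\R\frac{|R_{Q_*}(i\nu)|^2}{1+\nu^2}\,d\nu\le C\kappa^2R_{Q_*}(0)^2 .
\]
The function $R_{Q_*}(v)/(1+v)$ belongs to the Hardy space $H^2$ of the right half-plane. Therefore $|R_{Q_*}(r)/R_{Q_*}(0)|\le C\kappa(1+r)/\sqrt r$. Since
\[
\prod_{j\ge1}\Big(1+\frac{r^2}{z_j}\Big)=\frac{R_{Q_*}(r)}{R_{Q_*}(0)}\prod_i\Big(1+\frac r{v_i}\Big),
\]
we obtain \eqref{eq:poles}.
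\end{proof}

\section{The continuation to complex $n$}\label{sec:complex}

Throughout this section $a>\frac12$.

\subsection{Comparing two approximations}
For an integer $N\ge1$, call $\widetilde G\in\calR$ \emph{$N$-accurate at $n$} if $|\widetilde G(u)-G(u)|\le e^{-0.9N}|G(u)|$ at all points $u=\sin^2\pi y$ with
\begin{equation}\label{eq:set}
y=\frac kn,\quad k\ge1,\quad\Re y\le\frac12,\qquad\text{or}\qquad\frac25\le\Re y\le\frac12,\quad|\Im y|\le|b|+N .
\end{equation}

\begin{proposition}\label{prop:compare}
If $G_0$ and $G_1$ are $N$-accurate at $n$, then
\[
|Z(n;G_1)-Z(n;G_0)|\le C(1+|n|)^Ce^{Ca}\,K_n(G_0)^dK_n(G_1)^d\,e^{-0.9N}.
\]
\end{proposition}

\begin{proof}
Every $G_t$ is $N$-accurate at $n$. In particular $G_t(1)$ is within a factor $2$ of $G(1)$, so $Z(a;G_t)\le e^{Ca}$ by Proposition \ref{prop:real}. By \eqref{eq:K} and Proposition \ref{prop:Ward}, the function in brackets in \eqref{eq:var} is bounded by
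\[
C|n|e^{Ca}K_n(G_0)^dK_n(G_1)^d\,E_t(y),\qquad E_t(y)=\frac{|G_1(u)-G_0(u)|}{G_t(|u|)\sin\pi\xi}.
\]
On the set \eqref{eq:set} we have $E_t\le4e^{-0.9N}/\sin^2\pi\xi$, by \eqref{eq:St}.

Choose $\xi_*\in[\frac25,\frac12]$ at distance at least $\min(\frac1{20},\frac a{2|n|^2})$ from the integer multiples of $\Re\frac1n=a/|n|^2$. Move the line in \eqref{eq:Lambda} to $\Re y=\xi_*$. We cross at most $|n|^2$ poles. They belong to \eqref{eq:set}, and $\sin\pi\xi\ge|n|^{-2}$ at each of them. On the new line the kernel is $O(1+|n|)$. So the residues and the part $|s|\le|b|+N$ of the line satisfy the required bound.

On the rest of the line, \eqref{eq:St} gives
\[
\int_0^1E_t\,dt\le C\int_0^1\frac{G_0(|u|)+G_1(|u|)}{G_t(|u|)}\,dt\le C\Big(2+\Big|\ln\frac{G_1(|u|)}{G_0(|u|)}\Big|\Big)\le C(1+|s|).
\]
By \eqref{eq:kernel}, the integral of this against the kernel is at most $C(1+|b|)e^{-N}$.
\end{proof}

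Call a sequence $(G_N)$ in $\calR$ \emph{good at $n$} if $G_N$ is $N$-accurate at $n$ for all large $N$, and $K_n(G_N)^d=O(e^{0.42N})$. Since $2\cdot0.42<0.9$, Proposition \ref{prop:compare} shows that
\begin{equation}\label{eq:def}
Z(n;G):=\lim_{N\to\infty}Z(n;G_N)
\end{equation}
exists for every good sequence, and is the same for all of them. It remains to construct good sequences.

\subsection{The domain $\Omega_d$}
Let $\mm_*$ be the law of $r=\cosh\gamma$ under the probability measure $2\,d\gamma/(\pi\cosh\gamma)$ on $(0,\infty)$. Below, $\mm$ is always a non-negative combination of $\mm_*$ and a point mass $\delta_r$, $r>0$, and constants may depend on it. We say that $\mm$ \emph{controls} $n$ if
\begin{equation}\label{eq:control}
\ln\frac{|1-e^{-n\epsilon}|}{1-e^{-a\epsilon}}\le\frac12\int\ln\Big(1+\frac{r^2}{\sinh^2(\epsilon/2)}\Big)d\mm(r)\qquad(\epsilon>0).
\end{equation}
Put
\[
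\calC(\mm)=\int\!\!\int_0^\infty\ln\Big(1+\frac r{\cosh\pi s}\Big)ds\,d\mm(r),\qquad
\calS(\mm)=\int\!\!\int_0^\infty\ln\Big(1+\frac r{\sinh\pi s}\Big)ds\,d\mm(r).
\]
Both are finite. We call $\mm$ \emph{admissible} if $d\,\calC(\mm)\le\pi/4$.

We have $\calC(\delta_r)\le r/2$. The classical integrals
\[
\int_0^\infty\ln\Big(1+\frac{\cosh\gamma}{\cosh t}\Big)dt=\frac{\pi^2}8+\frac{\gamma^2}2,\qquad\int_0^\infty\frac{\gamma^2\,d\gamma}{\cosh\gamma}=\frac{\pi^3}8
\]
give $\calC(\mm_*)=\pi/4$. Also $\calS(\delta_r)\to0$ as $r\to0$, and
\begin{equation}\label{eq:S1}
\calS(\delta_1)<\int_0^\infty\ln\coth\frac{\pi s}2\,ds=\frac\pi4 .
\end{equation}

For $\mm=\mm_*$ and $z=\sinh^2(\epsilon/2)$, the substitution $r=1/\sin t$ turns the right-hand side of \eqref{eq:control} into
\[
\frac1\pi\int_0^{\pi/2}\ln\Big(1+\frac1{z\sin^2t}\Big)dt=\ln\frac{1+\sqrt{1+z}}{\sqrt z}=\ln\coth\frac\epsilon4 .
\]
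The left-hand side of \eqref{eq:control} is
\begin{equation}\label{eq:lhs}
\frac12\ln\Big(1+\frac{\sin^2(b\epsilon/2)}{\sinh^2(a\epsilon/2)}\Big)\le\frac12\ln\Big(1+\frac1{\sinh^2(a\epsilon/2)}\Big)=\ln\coth\frac{a\epsilon}2 .
\end{equation}
This yields the following admissible measures.
\begin{itemize}
\item[(a)] For $a_0\ge d$, the measure $\delta_{1/a_0}$ controls the half-plane $a\ge a_0$, since $\sinh(a\epsilon/2)\ge a_0\sinh(\epsilon/2)$ there.
\item[(b)] The measure $\mm_*/d$ controls a neighbourhood of each real point $a>\frac12$. Indeed, the left-hand side of \eqref{eq:lhs} is at most $b^2\epsilon^2/(8\sinh^2(a\epsilon/2))=O(b^2e^{-\epsilon/2})$ there, while $\ln\coth(\epsilon/4)\ge2e^{-\epsilon/2}$.
\item[(c)] If $d=1$ and $\frac12\le a_0\le1$, the measure $(2a_0-1)\delta_1+(2-2a_0)\mm_*$ controls the half-plane $a\ge a_0$, since $\ln\coth(a\epsilon/2)$ is convex and decreasing in $a$.
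\end{itemize}
Consider the open set of those $n$ with $a>\frac12$ that have a neighbourhood controlled by a single admissible measure. We define $\Omega_d$ to be its component containing $(\frac12,\infty)$. By (a)--(c), it has the shape claimed in Theorem \ref{thm:cont}.

\subsection{The choice of the interpolation points}
Fix $\tilde n=\tilde a+i\tilde b\in\Omega_d$ and integers $N,M\ge1$. Let $J$ be an even integer with $J\ge N(|\tilde b|+2N+1)$. We apply Proposition \ref{prop:Pade} to the following points:
\begin{itemize}
\item $\cosh(\pi j/N)$ for $0\le j\le J$, each taken once;
\item $\sin(\pi k/\tilde n)$ and its conjugate, each taken $M$ times, for all $k\ge1$ with $\Re(k/\tilde n)\le\frac12$.
\end{itemize}
The first family is a variant of Newman's points \cite{New}.

For $y=\frac12-\delta+is$ we have $v=\cosh\pi(s+i\delta)$, and the first family contributes to $|B(v)|$ the factor
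\[
\prod_{|j|\le J}\Big|\tanh\frac\pi2\Big(s-\frac jN+i\delta\Big)\Big|=\exp\Big(-\sum_{|j|\le J}\operatorname{artanh}\frac{\cos\pi\delta}{\cosh\pi(s-j/N)}\Big).
\]
Since $\cos\frac\pi{10}>0.95$ and $\int_\R dt/\cosh\pi t=1$, we obtain, with an absolute constant,
\begin{equation}\label{eq:B}
|B(v)|\le Ce^{-0.95N}\qquad(\tfrac25\le\Re y\le\tfrac12,\ |\Im y|\le|\tilde b|+N+1).
\end{equation}

For the second family we claim that
\begin{equation}\label{eq:second}
\int\sum_k\ln\Big(1+\frac r{|\sin(\pi k/\tilde n)|}\Big)d\mm(r)\le|\tilde b|\,\calS(\mm)+C\tilde a .
\end{equation}
If $|\tilde b|\ge\tilde a$, use $|\sin(\pi k/\tilde n)|\ge\sinh(\pi k|\tilde b|/|\tilde n|^2)$ and compare the sum with an integral. This gives the bound $\calS(\mm)|\tilde n|^2/|\tilde b|\le(|\tilde b|+\tilde a)\calS(\mm)$. If $|\tilde b|<\tilde a$, then $k\le\tilde a$ and $|\sin(\pi k/\tilde n)|\ge k/\tilde a$, so the sum is at most $\tilde a\int_0^1\ln(1+r/t)\,dt$. This proves \eqref{eq:second}.

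Put $G_{N,M}(u)=\varepsilon+\widehat G(u+\varepsilon)\in\calR$. We take $\varepsilon>0$ so small that $|G_{N,M}-\widehat G|\le\frac12e^{-0.9N}|G|$ on the rectangle in \eqref{eq:B}, and on fixed small discs around the points $k/\tilde n$.

Suppose that $\mm$ is admissible and controls $n$, and that $|n-\tilde n|\le1$. The pole at $-\varepsilon$ contributes at most $|n|/a$ to $K_n(G_{N,M})$. For the other poles we combine \eqref{eq:control}, \eqref{eq:poles} and \eqref{eq:second}; the shift by $\varepsilon$ only decreases the left-hand side of \eqref{eq:poles}. The sum over the first family is compared with an integral, and $\kappa\le1+N+2M|\tilde n|^4$. The result is
\begin{equation}\label{eq:cost}
K_n(G_{N,M})^d\le C(N+M+|\tilde n|)^C\exp\Big(\frac\pi8N+dM\big(|\tilde b|\,\calS(\mm)+C\tilde a\big)\Big).
\end{equation}
Note that $\pi/8<0.4$.

\begin{proof}[Proof of Lemma \ref{lem:main}]
\emph{Existence and growth.} Take $n=\tilde n$ and $M=1$. Then $B$ vanishes at the points $\sin(\pi k/n)$ that occur in \eqref{eq:set}. By \eqref{eq:acc} and \eqref{eq:B}, $G_{N,1}$ is $N$-accurate at $n$ for all $N\ge N_0$, where $N_0$ is an absolute constant. By \eqref{eq:cost} the sequence is good, so \eqref{eq:def} defines $Z(n;G)$ on $\Omega_d$. Bound $Z(n;G_{N_0,1})$ by \eqref{eq:K} and Proposition \ref{prop:real}(i), and the successive differences by Proposition \ref{prop:compare}. For every admissible $\mm$ that controls $n$ we get
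\[
|Z(n;G)|\le C(1+|n|)^C\exp\big(Ca+2d\,\calS(\mm)\,|b|\big).
\]
The measure in (a), with $a_0$ large, gives \eqref{eq:growth} with $\tau<\pi$. If $d=1$, the measure in (c), with $a_0<1$ close to $1$, gives \eqref{eq:growth} with $\tau<\pi/2$, by \eqref{eq:S1}.

\emph{Holomorphy.} Let an admissible $\mm$ control a neighbourhood of $\tilde n$. Take $M=\lceil\theta N\rceil$, with $\theta>0$ so small that \eqref{eq:cost} is $O(e^{0.42N})$. Choose a disc around $\tilde n$ so small that the following holds for every $n$ in it. If $\Re(k/n)\le\frac12$, then $\Re(k/\tilde n)\le\frac12$, the point $k/n$ lies in the disc fixed around $k/\tilde n$, and the Blaschke factor that vanishes at $\sin(\pi k/\tilde n)$ has modulus at most $e^{-1/\theta}$ at $\sin(\pi k/n)$. Then $|B|\le e^{-N}$ at these points. So the single sequence $G_{N,\lceil\theta N\rceil}$ is good at every point of the disc, with uniform constants. The convergence in \eqref{eq:def} is therefore uniform there, and $Z(\,\cdot\,;G)$ is holomorphic.

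\emph{Real $n$.} A good sequence converges to $G$ on $[1,\infty)$, hence on $(0,\infty)$ by Vitali's theorem. So $Z(a;G)$ is the limit found in Proposition \ref{prop:real}(ii), and equals $Z_a(G)$ at the integers. Since $Z(1;\cdot)=1$, the uniform convergence of $\ln Z(a;G_N)/(a-1)$ gives $Z'(1;G_N)\to Z'(1;G)$.
\end{proof}

\section{Calculating the mutual information}\label{sec:final}

We now prove Theorem \ref{thm:main}. We use two properties of relative entropy \cite[Theorem 5.15, Corollary 5.12]{OP}. First, if $E$ is a faithful normal conditional expectation onto $\mathcal B$ and $\omega'=\omega'\circ E$, then
\begin{equation}\label{eq:Petz}
S(\omega\|\omega')=S(\omega|_{\mathcal B}\|\omega'|_{\mathcal B})+S(\omega\|\omega\circ E).
\end{equation}
Second, relative entropy is the limit of its restrictions to any increasing sequence of subalgebras that generates the whole algebra. The use of \eqref{eq:Petz} to separate the charged fields comes from \cite{LX,CHMP}.

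The torus $\T\times\T$ acts on $\calM$. Let $E$ be the average over this action. Its range $\calM^0$ is generated by the operators $W(f)$ with $f\in(\calK^0)^d$.

\begin{lemma}\label{lem:entropy}
We have $S(\omega\|\omega\circ E)=\Theta'(1;L)$.
\end{lemma}

\begin{proof}
Both states are invariant under the diagonal torus. By \eqref{eq:Petz} we may restrict them to its fixed-point algebra, which is generated by the $W(f)$ with $f\in\calK^d$ and $\ell(f)\in L$. Let $\calM_N$ be generated by those with $f\in\calK_N^d$. These algebras increase to the fixed-point algebra, because $W$ is strongly continuous on $\calK^d$ with respect to $g$.

The operators $W(qe_N)$, $q\in L$, are central in $\calM_N$. By the Stone--von Neumann theorem we can identify $\calM_N$ with $B(\mathcal H_N)\otimes L^\infty(\T)$, where $W(qe_N)=e^{iq\cdot\phi}$. The expectation $E$ is then the average over $\phi$. With respect to the trace $\tr=\int d\phi\,\Tr$, the density of $\omega$ is
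\[
\rho=\sum_{q\in L}\int_{\{f\in\calK_N^d\,:\,\ell(f)=q\}}e^{-g(f,f)/2}\,W(-f)\,df ,
\]
where $df$ is the suitably normalised Liouville measure. In particular $\rho$ is bounded. The density $\rho_0$ of $\omega\circ E$ is the term $q=0$. It is a Gaussian density matrix, and by concavity $\tr\rho^a\le\tr\rho_0^a<\infty$ for $0<a\le1$. So $\tr\rho^n$ and $\tr\rho_0^n$ are holomorphic for $a>0$, and $O(e^{Ca})$ for $a\ge\frac12$.

For integer $n$, the Weyl relations express $\tr\rho^n$ as the integral of
\[
\exp\Big(-\frac12\sum_rg(f_r,f_r)-\frac i2\sum_{r<s}\sigma(f_r,f_s)\Big)
\]
over $f_1+\dots+f_n=0$, $\ell(f_r)=q_r$, summed over $q_r\in L$ with $\sum q_r=0$. The term $q=0$ is $\tr\rho_0^n$. Using $\sum f_r=0$ and $\sum_{r=1}^{n-1}(1-\frac{2r}n)e^{2\pi ikr/n}=i\cot\frac{\pi k}n$, we can write the exponent as
\[
-\frac1{2n}\sum_{k=1}^{n-1}Q_{k/n}(\hat f_{n-k},\hat f_k).
\]
For fixed $q$ this is a Gaussian integral over an affine space, and the real part of the exponent is negative definite. It therefore equals the integral for $q=0$ times the value of the integrand at the complex critical point. By \eqref{eq:crit}, that point is $\hat f_k=\hat q_kf_{k/n}$ in each component, where $f_{k/n}$ is formed with the sign of $\sigma$ that belongs to the component. The value is the summand of \eqref{eq:Zn} with $G=G_{\calK_N}$. Hence
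\begin{equation}\label{eq:ratio}
\tr\rho^n=Z(n;G_{\calK_N})\,\tr\rho_0^n
\end{equation}
for integer $n$, and for all $a>0$ by Carlson's theorem.

Since $\tr\rho\ln\rho_0=\tr\rho_0\ln\rho_0$, differentiating \eqref{eq:ratio} at $n=1$ shows that the relative entropy on $\calM_N$ is $Z'(1;G_{\calK_N})$. By Proposition \ref{prop:G} and Lemma \ref{lem:main}, it converges to $Z'(1;\calG)=\Theta'(1;L)$.
\end{proof}

\begin{remark}
By \eqref{eq:ratio} and Lemma \ref{lem:main}, $\tr\rho^a/\tr\rho_0^a\to\Theta(a;L)$ for every real $a>\frac12$, whatever the choice of the spaces $\calK_N$. So the continuation also gives the contribution of the charged fields to the R\'enyi entropies of non-integer order.
\end{remark}

The product state is invariant under $E$. On $\calM^0$ both $\omega$ and $\omega\otimes\omega$ are products over the $d$ currents. A change of chirality replaces the algebra of a current by its opposite, and does not change the relative entropy. Let $I_0$ be the mutual information of one current. Then \eqref{eq:Petz} and Lemma \ref{lem:entropy} give
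\[
I_L=d\,I_0+\Theta'(1;L).
\]
For the chiral free fermion, Longo and Xu \cite{LX} proved that $I_\Z=-\frac16\ln(1-x)$. This determines $I_0$ and proves \eqref{eq:IL}.

For the lattice of the compact boson, $\Theta_n(L)=\Theta_n(\eta^{1/2}\Z)\,\Theta_n(\eta^{-1/2}\Z)$. The product of the two continuations satisfies \eqref{eq:growth} with $\tau<\pi$, so it equals $\Theta(n;L)$. This proves \eqref{eq:Ieta}.

It remains to derive the explicit formulae. We follow Hardy's proof of Ramanujan's master theorem \cite[Chapter XI]{Har}. Drop the lattice $\sqrt\eta\,\Z$ from the notation, let $\delta=1-a_0\in(0,\frac12)$, and put
\[
\Phi(t)=\sum_{k=0}^\infty\frac{(-t)^k}{k!}\,\Theta_{k+1}.
\]
This is an entire function with $|\Phi(t)|\le Ce^{C|t|}$. Fix $0<\theta_0<\frac\pi2-\tau$. By \eqref{eq:growth}, Stirling's formula and a shift of the contour to the left,
\[
\Phi(t)=\frac1{2\pi i}\int_{\Re w=\delta}\Gamma(w)\,\Theta(1-w)\,t^{-w}\,dw\qquad(|\arg t|\le\theta_0),
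\]
where $\Gamma(w)$ is Euler's function. Hence $\Phi(t)=O(|t|^{-\delta})$ in this sector, and by Mellin inversion
\begin{equation}\label{eq:Mellin}
\Gamma(w)\,\Theta(1-w)=\int_0^\infty t^{w-1}\Phi(t)\,dt\qquad(0<\Re w<\delta).
\end{equation}
Subtract $\Gamma(w)=\int_0^\infty t^{w-1}e^{-t}dt$ and let $w\to0$. We get $\Theta'(1)=\int_0^\infty(e^{-t}-\Phi(t))\,dt/t$, which is \eqref{eq:D}.

Finally, $e^t\Phi(t/R)=\sum_kb_kt^k/k!$. As in analytic de-Poissonisation \cite{JS}, Cauchy's formula on $|t|=k$ gives
\[
|b_k|\le C\sqrt k\,\Big((k/R)^{-\delta}\int_{-\theta_0}^{\theta_0}e^{-k(1-\cos\theta)}d\theta+e^{-k(1-\cos\theta_0-C/R)}\Big)=O(k^{-\delta})
\]
if $R$ is large. We may therefore integrate term by term in \eqref{eq:Mellin}:
\[
R^w\,\Gamma(w)\,\Theta(1-w)=\sum_{k=0}^\infty b_k\frac{\Gamma(k+w)}{k!}.
\]
This is the first series in \eqref{eq:Newton} for $1-\delta<a<1$. That series converges absolutely and locally uniformly for $a>1-\delta$, so the identity persists there. Differentiation at $n=1$ gives the second series, and Theorem \ref{thm:main} is proved.

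\section{Conclusions}

We have shown that the theta functions of Calabrese, Cardy and Tonni can be continued in the number of replicas, that the continuation is unique in the Carlson class, and that the replica method gives the true mutual information of two intervals. This holds for the compact boson at every radius, rational or not, and for every other lattice theory. For the compact boson the answer is
\[
I=-\tfrac13\ln(1-x)+D_\eta+D_{1/\eta}-2D_1,
\]
with $D_\eta$ given by \eqref{eq:D} or \eqref{eq:Newton}. These formulae are exact at every cross ratio. They involve theta constants of all genera, and we do not claim that they reduce to classical special functions.

Our results concern the continuum theory; the convergence of the mutual information of the XXZ chain to \eqref{eq:Ieta} is a separate problem. We have also not treated the Ising formula of \cite{CCT11}, or more than two intervals. In the latter case $\calG$ becomes a matrix, and one would need matrix versions of Propositions \ref{prop:Ward} and \ref{prop:Pade}.

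\end{document}
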